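\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathcal B}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}

\newtheorem{thry}{Theorem}[section]
\newtheorem{pr}[thry]{Proposition}
\newtheorem{lm}[thry]{Lemma}
\newtheorem{dt}[thry]{Definition}
\theoremstyle{remark}
\newtheorem{re}[thry]{Remark}

\begin{document}

\title[Stable homotopy instanton invariants]
{Stable homotopy instanton invariants and irreducible 4-manifolds with $2\chi+3\sigma<0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guided by the product formula for cohomotopy Seiberg--Witten invariants, we associate an element of the stable stem $\pi_1^s=\Z_2$ with certain one-dimensional moduli spaces of $SO(3)$-instantons. We prove a vanishing theorem for connected sums and a product formula for sums along spheres of square $-2$.

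It follows that such a sum of two K3 surfaces, or more generally of two elliptic surfaces $E(n_1)$, $E(n_2)$ with $n_i$ even, is irreducible. These simply connected manifolds have $b_+$ and $b_-$ both even, so they are not almost complex for either orientation. They satisfy $2\chi+3\sigma=-2$, so they are non-spin counterexamples to the conjectured inequality $\chi\geq\frac32|\sigma|$ for simply connected irreducible 4-manifolds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

The purpose of this article is to carry the first layer of the cohomotopy refinement of Seiberg--Witten theory over to instantons, and to use it to detect a new kind of irreducible 4-manifold. All manifolds are smooth and oriented. A closed 4-manifold is \emph{irreducible} if each of its connected sum decompositions has a homotopy sphere as a summand.

Simply connected irreducible 4-manifolds need not be complex \cite{GM}, or even symplectic \cite{Sz}, \cite{FS3}. However, their irreducibility has been proved with Donaldson polynomials or Seiberg--Witten invariants, and these require $b_+$ to be odd. This has left open two basic questions (see \cite[Chapter 4]{K}, \cite[Chapter 10]{GS}, \cite{St}). Let $X$ be simply connected and irreducible, with $b_2(X)>0$.
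\begin{enumerate}
\item Is $X$ almost complex for one of its orientations? Equivalently, is one of the numbers $b_+(X)$, $b_-(X)$ odd?
\item Does $X$ satisfy the ``$3/2$ inequality'' $\chi(X)\geq\frac32|\sigma(X)|$? Equivalently, is $2\chi+3\sigma\geq0$ for both orientations?
\end{enumerate}
Simple connectivity matters here, since otherwise one can use the invariants of covering spaces (see \cite{CT} for a recent example).

Cohomotopy invariants are natural tools for these questions, because they make sense for even $b_+$. They were introduced by Bauer and Furuta \cite{BF}. Okonek and Teleman \cite{OT} developed a general formalism for them, intended also for other gauge theories. Their product formula \cite[Sections 3.2.3, 4.3]{OT} is an abstract form of the mechanism behind Bauer's connected sum theorem \cite{B1}. Two isolated solutions of $S^1$-equivariant problems combine to a circle of solutions. Homology does not see this circle, but it can represent the Hopf element $\eta\in\pi_1^s$. The manifolds detected by Bauer's theorem are connected sums.

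We will find the same mechanism in instanton theory, on manifolds which are not connected sums. Let $S_i\subset X_i$ ($i=1,2$) be embedded spheres of square $-2$. The boundary of a tubular neighborhood of $S_i$ is $\RP^3$, which has an orientation reversing isometry. Gluing the two complements by this isometry gives an oriented manifold
$$X_1\#_2X_2\ .$$
This construction is well known (see \cite{B2}), and $K3\#_2K3$ is an old candidate for a negative answer to the first question.

Let $E(n)$ be the simply connected relatively minimal elliptic surface with a section and with $\chi=12n$, so that $E(2)=K3$. Choose the fibration to have a fiber of type $\tilde E_8$, and let $S\subset E(n)$ be a component of this fiber which misses the section. We form sums along these spheres.

\begin{thry}\label{main}
Let $n_1,n_2\geq2$ be even, and put $n_1+n_2=2k$. The manifold $X=E(n_1)\#_2E(n_2)$ is simply connected and irreducible. It satisfies
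$$b_+(X)=4k-2\ ,\qquad b_-(X)=20k-4\ ,\qquad 2\chi(X)+3\sigma(X)=-2\ .$$
In particular, both questions above have a negative answer.
\end{thry}

By Freedman's theorem, $(4k-2)\CP^2\#(20k-4)\overline{\CP}{}^2$ therefore has an irreducible smooth structure for every $k\geq2$. The first example is $K3\#_2K3$, with $\chi=44$ and $\sigma=-30$. The examples are not spin. They do not decide the $3/2$ conjecture for spin manifolds, or the $11/8$ conjecture.

\subsection{Summary of results}

The anti-self-duality map is not proper, so the formalism of \cite{OT} does not apply to it directly. We work on the other side of the Pontryagin--Thom correspondence, with moduli spaces whose dimension is too small for bubbling.

In Section \ref{index} we compute the second Stiefel--Whitney class of the index bundle on the space of irreducible $SO(3)$-connections. It vanishes when the expected dimension is $1$ and $b_+\equiv2\pmod4$.

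In Section \ref{invariants} we use this to give a one-dimensional moduli space a spin structure. Its bordism class is an invariant
$$\{X,w\}\in\Omega_1^{\rm spin}=\pi_1^s=\Z_2\ ,$$
where $w\neq w_2(X)$ is the Stiefel--Whitney class of the bundle.

In Section \ref{properties} we prove the following.
\begin{enumerate}
\item The invariant of a connected sum vanishes if $w$ is non-trivial on both summands.
\item If $w$ is non-trivial on the separating $\RP^3$, then, under suitable hypotheses, the invariant of $X_1\#_2X_2$ is $\eta$ times a product of two Donaldson invariants of degree zero. The reason is that the relevant flat connection on $\RP^3$ has stabilizer $O(2)$, so the gluing parameters form circles.
\item For the manifolds of Theorem \ref{main}, the classes with non-zero invariant are too numerous to be compatible with a connected sum decomposition.
\end{enumerate}
The Appendix contains two lemmas on families of Fredholm operators.

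The closest earlier invariants are the 2-torsion instanton invariants of Fintushel--Stern \cite{FS1} and their $SO(3)$ version, due to Sasahira \cite{Sa2}. They use a class in the first cohomology of the space of connections, which exists only for $w=w_2(X)$. We work in the complementary case, where that space is simply connected. Spin bordism classes of Seiberg--Witten moduli spaces were studied in \cite{Sa1}. The passage from (1) to irreducibility follows Donaldson's argument for the K3 surface \cite{D1}, \cite[Chapter 9]{DK}. We use the standard analysis of instantons on long necks, recalled in Section \ref{necks}, and the known Donaldson invariants of elliptic surfaces.

\section{The index bundle on the space of connections}\label{index}

\subsection{Definition of the index bundle}\label{defind}

Let $X$ be a closed simply connected 4-manifold. For $w\in H^2(X;\Z_2)$ let $w^2\in\Z_4$ be the square of an integral lift. The $SO(3)$-bundles $E$ over $X$ are classified by $w=w_2(E)$ and $p=p_1(E)\in\Z$, subject only to $p\equiv w^2\pmod 4$ \cite{DW}. We identify the rank 3 bundle $E$ with its adjoint bundle. A connection $A$ defines the elliptic operator
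$$D_A=d_A^*\oplus d_A^+:\Omega^1(E)\longrightarrow\Omega^0(E)\oplus\Omega^+(E)$$
of index
\begin{equation}\label{dim}
d(E)=-2p-3(1+b_+(X))\ .
\end{equation}
Thus $E$ is determined by $w$ and $d(E)$.

Holonomy groups over $X$ are connected. Hence a connection either has trivial stabilizer, and is called irreducible, or preserves a splitting $E=\underline\R\oplus L$ with $L$ a complex line bundle. Let $\B^*$ be the space of gauge equivalence classes of irreducible connections, and let $\E\to\B^*\times X$ be the universal $SO(3)$-bundle. We need the following result of Akbulut, Mrowka and Ruan \cite{AMR} (see also \cite{Sa2}).

\begin{pr}\label{sc}
If $w_2(E)\neq w_2(X)$, then $\B^*$ is simply connected.
\end{pr}

Let $P=(P_z)$ be a family of real Fredholm operators over a compact space. Choose a finite dimensional subspace $U$ of the target which is transverse to all the images. The spaces $K_z=P_z^{-1}(U)$ form a vector bundle $K$, and the index bundle of $P$ is $K-\underline U$. Where $P_z$ is surjective there is an exact sequence
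\begin{equation}\label{exact}
0\longrightarrow\ker P_z\longrightarrow K_z\longrightarrow U\longrightarrow0\ ,
\end{equation}
so a trivialization of the kernels gives a stable trivialization of the index bundle.

We write $\Ind$ for the index bundle of the operators $D_A$, on any compact family in $\B^*$. The space of metrics is contractible, so the metric may be allowed to vary in the family.

\subsection{The computation of $w_2(\Ind)$}

\begin{pr}\label{w2}
Let $C$ be a closed oriented surface mapped to $\B^*$, and let $x\in X$. Then
$$\langle w_2(\Ind),[C]\rangle=\frac{d(E)+1+b_+(X)}{2}\,\langle w_2(\E),[C\times\{x\}]\rangle\quad\hbox{in }\Z_2\ .$$
In particular, this number vanishes when $d(E)=1$ and $b_+(X)\equiv2\pmod4$.
\end{pr}

\begin{proof}
We compare $D_A$ with a Dirac operator, as is customary in orientability arguments. We may assume that $C$ is connected. Choose a $Spin^c$-structure with spinor bundles $\Sigma^\pm$, Chern class $c$ and Dirac operator $\mathcal D:\Gamma(\Sigma^-)\to\Gamma(\Sigma^+)$.

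Since $\Sigma^+$ has real rank 4, it has a unit section outside a ball around $x$. There, Clifford multiplication on this section gives real isomorphisms $\Lambda^1\cong\Sigma^-$ and $\Lambda^0\oplus\Lambda^+\cong\Sigma^+$. Up to constant factors, they identify the symbols of $d^*\oplus d^+$ and $\mathcal D$. The difference of the two real symbol classes is therefore supported in the ball. It is an integer multiple, say $j$ times, the generator of $KR(T\R^4)\cong\Z$, and this generator is the direct image of $1$ under the inclusion of $x$.

Twisting with $\E$ and using the index theorem for real families \cite{AS}, we get
$$\Ind=(\Ind\mathcal D_{\E\otimes\C})_\R+j\,\E|_{C\times\{x\}}\quad\hbox{in }KO(C)\ .$$
The untwisted identity reads $-(1+b_+)=2\ind_\C\mathcal D+j$, so $j\equiv1+b_+\pmod2$.

Let $e\in\{0,1\}$ be the value of $w_2(\E)$ on $C\times\{x\}$. Let $u$ be the positive generator of $H^2(C;\Z)$, and let $\tilde w$ be an integral lift of $w$. Since $H^1(X;\Z_2)=0$, the class $\tilde w+eu$ lifts $w_2(\E)$. Hence $p_1(\E)\equiv(\tilde w+eu)^2\pmod4$. The index theorem for complex families gives
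$$\langle c_1(\Ind\mathcal D_{\E\otimes\C}),[C]\rangle=\pm\tfrac12\langle p_1(\E)\,c,[C\times X]\rangle\equiv e\,(\tilde w\cdot c)\equiv e\,p\pmod2\ ,$$
because $c$ is characteristic. Therefore $\langle w_2(\Ind),[C]\rangle=e\,(p+1+b_+)$. By (\ref{dim}) we have $p+1+b_+=-\frac12(d(E)+1+b_+)$.
\end{proof}

\section{Invariants associated with one-dimensional instanton moduli spaces}\label{invariants}

\subsection{The construction of $\{X,w\}$}

An \emph{instanton} is an anti-self-dual connection of finite energy. It is \emph{regular} if $d_A^*$ is injective on $E$-valued self-dual forms of class $L^2$.

Suppose that $b_+(X)\geq2$, $w=w_2(E)\neq0$ and $d(E)\in\{0,1\}$. Call a metric $g$ \emph{good} if all instantons in bundles $E'$ with $w_2(E')=w$ and $d(E')\leq d(E)$ are irreducible and regular. For such a metric the bundles with $d(E')\leq d(E)-8$ carry no instantons. By Uhlenbeck's theorem the moduli space $M_g(E)\subset\B^*$ is then a compact manifold of dimension $d(E)$.

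Good metrics exist. Any two are joined by a path whose parameterized moduli space is a compact cobordism consisting of irreducible connections \cite[Sections 4.3, 4.4, 9.1]{DK}. For $d(E)=0$, the number of points of $M_g(E)$ modulo 2 is the reduction of Donaldson's invariant of degree zero. We denote it by $q(X,w)\in\Z_2$.

\begin{dt}
The pair $(X,w)$ is admissible if $b_+(X)\equiv2\pmod4$, $w\notin\{0,w_2(X)\}$, and there is a bundle $E$ with $w_2(E)=w$ and $d(E)=1$.
\end{dt}

Let $(X,w)$ be admissible, let $g$ be good, and let $\Gamma$ be one of the circles of $M_g(E)$. Along $\Gamma$ the operator $D_A$ is surjective with kernel $T_A\Gamma$. A nowhere vanishing tangent field thus gives a stable trivialization $\tau$ of $\Ind|_\Gamma$. By Proposition \ref{sc}, $\Gamma$ bounds a map of the unit disk $\Delta\subset\C$ to $\B^*$. Put
$$\omega(\Gamma):=\langle w_2(\Ind,\tau),[\Delta,\partial\Delta]\rangle\in\Z_2\ .$$
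This is the obstruction to extending $\tau$ over the disk. It does not depend on the tangent field, and by Proposition \ref{w2} it does not depend on the disk.

\begin{dt}
The invariant of the admissible pair $(X,w)$ is
$$\{X,w\}:=\sum_{\Gamma\subset M_g(E)}\big(1+\omega(\Gamma)\big)\in\Z_2\ .$$
\end{dt}

In other words, $\Ind$ has an essentially unique spin structure, and $\{X,w\}$ is the spin bordism class of the moduli space. A circle with $\omega(\Gamma)=0$ has the Lie group spin structure, and represents $\eta$.

\subsection{Independence of the metric}

\begin{pr}\label{indep}
The element $\{X,w\}$ does not depend on the good metric $g$.
\end{pr}

\begin{proof}
Let $\mathcal M$ be the parameterized moduli space for a generic path between two good metrics. It is a compact surface mapped to $\B^*$. The linearized equation gives a stable isomorphism $T\mathcal M\cong\Ind\oplus\underline\R$. On the boundary, this is the splitting into the tangent and the normal line.

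Since $\B^*$ is simply connected, $\Ind$ is orientable, and so is $\mathcal M$. Cap off the boundary circles with disks in $\B^*$ to obtain a closed oriented surface $C$. The relative class $w_2$ of $T\mathcal M$, for the framing of the boundary by tangent and normal, is $\chi(\mathcal M)$ modulo 2. Proposition \ref{w2} gives
$$0=\langle w_2(\Ind),[C]\rangle=\chi(\mathcal M)+\sum_{\Gamma\subset\partial\mathcal M}\omega(\Gamma)=\sum_{\Gamma\subset\partial\mathcal M}\big(1+\omega(\Gamma)\big)\ .$$
The last equality holds because the Euler characteristic of a compact orientable surface has the parity of the number of its boundary circles.
\end{proof}

\subsection{Instantons on manifolds with long necks}\label{necks}

Let $Y$ be $S^3$ or $\RP^3$, with the round metric. For a flat $SO(3)$-connection $\gamma$ on $Y$ one has $H^1(Y;\gamma)=0$. Put $h(\gamma)=\dim H^0(Y;\gamma)$. The trivial connection has $h=3$. On $\RP^3$ there is exactly one other flat connection $\alpha$, with holonomy ${\rm diag}(1,-1,-1)$. It satisfies
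$$w_2(\alpha)\neq0\ ,\qquad {\rm Aut}(\alpha)=O(2)\ ,\qquad h(\alpha)=1\ .$$

Let $Z$ be a simply connected 4-manifold with one cylindrical end modeled on $Y$. Extend the coordinate $t$ of the end to a smooth function on $Z$. In a suitable gauge, an instanton $A$ on $Z$ converges exponentially to a flat connection $\gamma$.

Fix a small $\varepsilon>0$. For any connection $A$ with this asymptotic behavior, the operators
$$D_A^{\pm\varepsilon}:=e^{\pm\varepsilon t}D_Ae^{\mp\varepsilon t}:L^2_1\longrightarrow L^2$$
are Fredholm. Put $d(A):=\ind D_A^{\varepsilon}$. Then $\ind D_A^{-\varepsilon}=d(A)+h(\gamma)$. For a regular instanton, the cokernel of $D_A^{\varepsilon}$ is the Lie algebra of its stabilizer, and $D_A^{-\varepsilon}$ is surjective. The operator $D^\varepsilon$ on ordinary real forms has index $-(1+b_+(Z))$. For these facts see \cite[Chapters 3, 4]{D2}.

Given two such manifolds $Z_1$, $Z_2$ and an orientation reversing isometry of their cross-sections, cut the ends at $t=T$ and glue. This gives a closed manifold $X$ with a metric $g_T$. Let $A_i$ be connections on $Z_i$, and let $\rho$ be an isomorphism between their flat limits. Cutting off near $t=T$ and gluing by $\rho$ gives a connection $A_1\#_\rho A_2$. Its bundle $E$ satisfies
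\begin{equation}\label{add}
d(E)=d(A_1)+d(A_2)+h(\gamma)\ .
\end{equation}

We use the following standard results; see \cite[Sections 4.3, 7.2, 7.3]{DK}, \cite[Chapters 4, 5]{D2} and \cite{MMR}. For $Y=\RP^3$ they are the orbifold versions of the results on connected sums.

\begin{description}
\item[A1] (generic metrics) After an arbitrarily small change of the metric on a compact part of $Z$, all irreducible instantons are regular, and so have $d\geq0$. If $b_+(Z)>0$, one can also arrange that all non-flat instantons are irreducible. In this case there are only finitely many instantons with $d=0$ and a given $w_2\neq0$, up to isomorphism.

\item[A2] (compactness) A sequence of $g_T$-instantons in a bundle $E$, with $T\to\infty$, has a subsequence converging to a broken instanton. This consists of instantons $A_i$ on $Z_i$ with Stiefel--Whitney classes $w_2(E)|_{Z_i}$, a chain of $r\geq0$ non-flat instantons on $\R\times Y$, and $m\geq0$ bubbles. One has
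\begin{equation}\label{count}
d(E)\geq d(A_1)+d(A_2)+h(\gamma)+r+8m\ ,
\end{equation}
where $\gamma$ is the limit of $A_1$.

\item[A3] (gluing) Let $A_1$, $A_2$ be regular instantons with $\ker D_{A_i}^\varepsilon=0$, with $A_1$ irreducible. Let $I$ be the space of isomorphisms between their limits. For large $T$ there is a continuous family of regular irreducible $g_T$-instantons
$$A_1\#_\rho A_2+a_\rho\quad(\rho\in I)\ ,\qquad \lim_{T\to\infty}\ \sup_\rho\|a_\rho\|_{L^4}=0\ .$$
It embeds $I/{\rm Stab}(A_2)$ in the union of the moduli spaces of $X$. Any sequence which converges to $(A_1,A_2)$ as in {\bf A2}, with $r=m=0$, eventually lies in the image.
\end{description}

Suppose now that $Y=\RP^3$. The Mayer--Vietoris sequence with coefficients in $\Z_2$ reads
\begin{equation}\label{MV}
0\to H^1(Y)\to H^2(X)\to H^2(Z_1)\oplus H^2(Z_2)\to H^2(Y)\ .
\end{equation}
Let $\delta\in H^2(X;\Z_2)$ be the image of the generator of $H^1(Y;\Z_2)$. A pair of classes on $Z_1$, $Z_2$ which are both non-trivial on $Y$ has exactly two extensions to $X$, and these differ by $\delta$.

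\begin{lm}\label{two}
Let $A_1$, $A_2$ be connections with limit $\alpha$. The two components of $I\cong O(2)$ give bundles over $X$ whose Stiefel--Whitney classes are the two extensions of $(w_2(A_1),w_2(A_2))$.
\end{lm}

\begin{proof}
It suffices to show that the two classes differ. A generator of $\pi_1(Y)$ bounds singular disks in $Z_1$ and $Z_2$, which together form a sphere in $X$. Trivialize the flat bundle along this loop so that parallel transport is the rotation $R(\pi s)$, $s\in[0,1]$, about a fixed axis. An automorphism $\kappa\in O(2)\setminus SO(2)$ is then given by
$$s\longmapsto R(\pi s)\,\kappa\,R(-\pi s)=R(2\pi s)\,\kappa\ .$$
This is the non-trivial loop in $SO(3)$. Composing $\rho$ with $\kappa$ therefore changes the value of $w_2$ on the sphere.
\end{proof}

Let $N$ be the disk bundle of Euler number $-2$ over a sphere $S$, with a cylindrical end attached. It is negative definite. So for every $j\geq1$ it carries a unique reducible instanton $B_j$ in the bundle $\underline\R\oplus L_j$, where $L_j$ has degree $j$ on $S$. These are all the non-flat reducible instantons. The limit of $B_j$ is $\alpha$ exactly when $j$ is odd.

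\begin{lm}\label{cap}
There is a metric on $N$ with the following properties. The instanton $B_1$ is regular, with $d(B_1)=-1$ and $\ker D^\varepsilon_{B_1}=0$. Every other instanton with limit $\alpha$ has $d\geq0$.
\end{lm}

\begin{proof}
Two copies of $N$ glue to a closed simply connected manifold with $b_+=0$. For odd $j$, the bundle obtained from two copies of $B_j$ has $p_1=2\cdot(-j^2/2)$. By (\ref{dim}) and (\ref{add}) we get $2j^2-3=2d(B_j)+1$, so $d(B_j)=j^2-2$.

The Eguchi--Hanson metric on $N$ has vanishing scalar curvature and vanishing self-dual Weyl curvature. By the Weitzenb\"ock formula, an $L^2$ harmonic self-dual form with values in an instanton bundle is parallel, hence zero. So $B_1$ is regular for this metric.

Regularity is conformally invariant, and the Eguchi--Hanson metric is conformal to a metric which converges exponentially to the round cylinder. Surjectivity of $D^\varepsilon_{B_1}$ on $L_1$-valued forms is an open condition. Hence $B_1$ stays regular when we make the metric exactly cylindrical far out on the end, and then perturb it slightly as in {\bf A1}. Finally, $D^\varepsilon_{B_1}$ has index $-1$ and a one-dimensional cokernel, so it is injective.
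\end{proof}

\section{Fundamental properties of the invariant}\label{properties}

\subsection{A vanishing theorem}

\begin{thry}\label{vanishing}
Let $(X,w)$ be admissible. If $X=X'\#X''$ and $w$ is non-trivial on both summands, then $\{X,w\}=0$.
\end{thry}

\begin{proof}
Let $Z_1$, $Z_2$ be the punctured summands, with metrics as in {\bf A1}. We claim that for large $T$ there is no $g_T$-instanton with $w_2=w$ and $d(E)\leq1$. Only finitely many bundles have to be considered, since instantons require $p_1\leq0$.

Otherwise {\bf A2} gives instantons $A_1$, $A_2$. They are not flat, because $Z_i$ is simply connected and $w|_{Z_i}\neq0$. If $A_i$ is irreducible, then $d(A_i)\geq0$. If it preserves a splitting $\underline\R\oplus L$, then $b_+(Z_i)=0$ and
$$d(A_i)=-2c_1(L)^2-3\geq-1\ .$$
The second case occurs for at most one $i$, since $b_+(X)>0$. Now (\ref{count}) gives $1\geq-1+3$, which is absurd.

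So for large $T$ the metric $g_T$ is good and its moduli space is empty.
\end{proof}

\subsection{A product formula}

Let $X_1$, $X_2$ be closed simply connected 4-manifolds with $b_+(X_i)\equiv3\pmod4$. Let $S_i\subset X_i$ be spheres of square $-2$ whose complements $Z_i$ are simply connected, and put $X=X_1\#_2X_2$.

\begin{thry}\label{product}
Let $E_i\to X_i$ be $SO(3)$-bundles with $d(E_i)=0$, such that $w_i=w_2(E_i)$ is non-zero on $S_i$. Suppose that $E_1\cong\underline\R\oplus L$, where $L$ has degree $1$ on $S_1$. Let $w\in H^2(X;\Z_2)$ be either of the two classes with $w|_{Z_i}=w_i|_{Z_i}$. Then $(X,w)$ is admissible, and
$$\{X,w\}=q(X_1,w_1)\,q(X_2,w_2)\ .$$
\end{thry}

\begin{proof}
The manifold $X$ is simply connected, and $b_+(X)=b_+(X_1)+b_+(X_2)\equiv2\pmod4$. The class $w$ is non-trivial on $Y=\RP^3$, whereas $w_2(X)|_Y=0$. So $w\notin\{0,w_2(X)\}$.

Write $X_i=Z_i\cup N$. The bundle $E_i$ has a connection obtained by gluing $B_1$ to a connection on $Z_i$ with limit $\alpha$. By (\ref{add}), the latter has $d=0$. Glue these two connections on $Z_1$ and $Z_2$. By (\ref{add}) and Lemma \ref{two} we obtain a bundle $E$ with $w_2(E)=w$ and $d(E)=1$. Thus $(X,w)$ is admissible.

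Fix metrics on $Z_i$ as in {\bf A1}, and on $N$ as in Lemma \ref{cap}. Every instanton on $Z_i$ with Stiefel--Whitney class $w_i|_{Z_i}$ has limit $\alpha$, and is irreducible and regular. Let $\mathcal S_i$ be the finite set of isomorphism classes of those with $d=0$. For these the operator $D^\varepsilon$ is invertible.

\medskip\noindent
\emph{Step 1. The cardinality of $\mathcal S_i$ is $q(X_i,w_i)$ modulo 2.}

Stretch the neck in $X_i=Z_i\cup N$, and consider instantons in bundles with $w_2=w_i$ and $d\leq0$. For a limit with components $A$ on $Z_i$ and $B$ on $N$, (\ref{count}) gives
$$0\geq d\geq d(A)+d(B)+1+r+8m\ .$$
By Lemma \ref{cap} this forces $d=0$, $A\in\mathcal S_i$, $B=B_1$ and $r=m=0$.

Conversely, {\bf A3} produces two instantons from each $A\in\mathcal S_i$, indexed by $O(2)/SO(2)$. By Lemma \ref{two}, exactly one of them has $w_2=w_i$. So for large $T$ the metric is good, and $M_{g_T}(E_i)$ is in bijection with $\mathcal S_i$.

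\medskip\noindent
\emph{Step 2. For large $T$, the space $M_{g_T}(E)$ consists of one circle for each element of $\mathcal S_1\times\mathcal S_2$.}

For a limit of instantons on $X$ with $w_2=w$ and $d\leq1$, we have
$$1\geq d\geq d(A_1)+d(A_2)+1+r+8m\ .$$
Hence $d=1$, $A_i\in\mathcal S_i$ and $r=m=0$. By {\bf A3}, each pair $(A_1,A_2)$ gives a copy of $O(2)$ consisting of regular irreducible instantons. By Lemma \ref{two}, exactly one of its two circles has $w_2=w$. This proves the assertion, and shows that $g_T$ is good.

It remains to show that $\omega(\Gamma)=0$ for the circle $\Gamma$ associated with $(A_1,A_2)$.

\medskip\noindent
\emph{Step 3. We construct a disk in $\B^*$ bounded by $\Gamma$.}

We first extend a parallel unit section of $\alpha$ to a unit section of the bundle of $A_1$. By Step 1, gluing this bundle to the bundle of $B_1$ gives $E_1$. Over $N$ we then have two unit sections of $E_1$. One comes from the splitting $E_1\cong\underline\R\oplus L$, and the other is the parallel section of $B_1$.

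The orthogonal complements of both sections have degree $1$ on $S_1$. The difference of these degrees is twice the obstruction to a homotopy between the sections, so they are homotopic over $N\simeq S^2$. The first section extends over $X_1$, hence so does the second. This gives a splitting $\underline\R\oplus L'$ of the bundle of $A_1$ which agrees on the end with the parallel splitting of $\alpha$.

Write $A_1=A^0+\beta$, where $A^0$ preserves this splitting and $\beta\in\Omega^1(L')$ decays exponentially. For $|z|=1$ let $u_z$ be the gauge transformation of this bundle which multiplies $L'$ by $z$. Then
$$u_z(A_1)=A^0+z\beta\ .$$
On the end, $u_z$ runs through $SO(2)\subset{\rm Aut}(\alpha)$. So varying the gluing parameter in its circle is equivalent to keeping it fixed and applying $u_z$ to $A_1$. For a fixed $\rho$ in this circle, put
$$A(z):=(A^0+z\beta)\#_\rho A_2\ ,\qquad z\in\Delta\ .$$
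These are connections in one bundle $E$. The circle $\Gamma$ is parameterized by $A(z)+a_z$, $|z|=1$, where $\|a_z\|_{L^4}\to0$ uniformly as $T\to\infty$.

Our disk consists of the family $A(z)$ together with the collar
\begin{equation}\label{collar}
A(z)+s\,a_z\ ,\qquad |z|=1\ ,\ 0\leq s\leq1\ .
\end{equation}
Choose a compact domain in $Z_2$ on which $A_2$ is irreducible. On this domain all connections of the disk are $L^4$-close to $A_2$. They are therefore irreducible for large $T$.

\medskip\noindent
\emph{Step 4. We compute the obstruction on this disk.}

The operator $D_{A_2}^{-\varepsilon}$ is surjective of index $1$. Choose a functional $\ell$, given by the $L^2$ product with a compactly supported form on $Z_2$, which is non-zero on its kernel. Then
$$Q:=(D_{A_2}^{-\varepsilon},\ell):L^2_1\longrightarrow L^2\oplus\R$$
is invertible. On $Z_1$ consider the family
$$P_z:=D^{\varepsilon}_{A^0+z\beta}\ ,\qquad z\in\Delta\ .$$
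For $|z|=1$ the operator $P_z$ is conjugate to $D^\varepsilon_{A_1}$, so it is invertible. The relative index $\iota(P)\in\Z_2$ of Section \ref{relative} is thus defined.

The two weights fit together on $X$. Let $f$ be the function equal to $e^{\varepsilon t}$ on the $Z_1$ side and to $e^{\varepsilon(2T-t)}$ on the $Z_2$ side. For a connection $A$ in $E$, put
$$\mathbf D_A:=(fD_Af^{-1},\ell)\ .$$
Then $\mathbf D_{A(z)}$ is the operator obtained by gluing $P_z$ and $Q$. By Lemma \ref{lingluing}, for large $T$ it is invertible on $|z|=1$, with inverse bounded independently of $T$, and its relative index is $\iota(P)$.

Replacing $A(z)$ by $A(z)+sa_z$ adds a term of order zero, which commutes with $f$. Its norm as a map $L^2_1\to L^2$ is at most a constant times $\|a_z\|_{L^4}$, and the constant is independent of $T$. So for large $T$ the operators $\mathbf D_A$ are invertible on the whole collar (\ref{collar}). Their relative index on the full disk is still $\iota(P)$.

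Along $\Gamma$, invertibility of $\mathbf D_A$ means that $a\mapsto\ell(fa)$ trivializes the line bundle $\ker D_A=T\Gamma$. This trivialization is a nowhere vanishing tangent field, so it can be used to compute $\omega(\Gamma)$. By Remark \ref{augment},
$$\omega(\Gamma)=\iota(P)\ .$$

Finally, $P$ is equivariant: $P_{\zeta z}=u_\zeta P_zu_\zeta^{-1}$ for $|\zeta|=1$. At the center, $P_0$ is the direct sum of the operator on real forms and a complex linear operator on $L'$-valued forms. The first has index $-(1+b_+(X_1))$. Let $\nu$ be the complex index of the second. Since $\ind P_0=\ind P_1=0$, we have $2\nu=1+b_+(X_1)$. Lemma \ref{equivariant} now gives
$$\omega(\Gamma)=\iota(P)\equiv\frac{1+b_+(X_1)}2\equiv0\pmod2\ .$$

Every circle therefore contributes $1$ to $\{X,w\}$, and the formula follows from Steps 1 and 2.
\end{proof}

\subsection{The irreducibility theorem}

We identify homology and cohomology classes of closed 4-manifolds by Poincar\'e duality. Let $n\geq2$ be even, so that $E(n)$ is spin. One has $b_+(E(n))=2n-1\equiv3\pmod4$ and $b_-(E(n))=10n-1$.

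Let $F$ be a regular fiber and $\Sigma$ the section. Both are disjoint from $S$. Some other component $S'$ of the $\tilde E_8$ fiber meets $S$ transversally in one point. Hence the meridian of $S$ bounds a disk in the complement of $S$, and this complement is simply connected.

\begin{lm}\label{elliptic}
Let $v\in H^2(E(n);\Z_2)$ satisfy
\begin{equation}\label{conditions}
v\cdot S=1\ ,\qquad v\cdot F=1\ ,\qquad v^2\equiv n\pmod4\ .
\end{equation}
Then there is a bundle $\underline\R\oplus L$ with $w_2=v$ and $d=0$, such that $L$ has degree $1$ on $S$. Moreover $q(E(n),v)=1$.
\end{lm}

\begin{proof}
Choose an integral lift $c_0$ of $v$. Adding an even multiple of $S'$, we may assume $c_0\cdot S=1$. The classes $F$ and $G=\Sigma+\frac n2F$ span a hyperbolic plane orthogonal to $S$. For $c=c_0+2(xF+yG)$ one has
$$c^2=c_0^2+4\big(x(c_0\cdot F+2y)+y\,c_0\cdot G\big)\ .$$
Choose $y$ with $c_0\cdot F+2y=1$. Since $c_0^2\equiv-3n\pmod4$, we can then choose $x$ with $c^2=-3n$. By (\ref{dim}), the line bundle $L$ with Chern class $c$ has the required properties.

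The last assertion is a known computation \cite{Fr}. It can also be read off from the Donaldson series of $E(n)$, which is $\exp(\mathsf Q/2)\sinh^{n-2}(F)$, with $\mathsf Q$ the intersection form \cite{FS2}. Since $c\cdot F$ is odd, the structure theorem of \cite{KM} shows that the series for the class $c$ is $\pm\exp(\mathsf Q/2)\cosh^{n-2}(F)$. Its constant term $\pm1$ is the signed number of points of the zero-dimensional moduli space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $X_i=E(n_i)$. The manifold $X=Z_1\cup Z_2$ is simply connected. One has
$$b_+(X)=b_+(X_1)+b_+(X_2)\ ,\qquad b_-(X)=b_-(X_1)+b_-(X_2)-2\ ,$$
which gives the stated numerical invariants.

Put $V=H^2(X;\Z_2)$ and $V_i=H^2(X_i;\Z_2)$, and let $r_i=\dim V_i\geq22$. Then $\dim V=r_1+r_2-2$, and restriction identifies $H^2(Z_i;\Z_2)$ with $V_i/\langle S_i\rangle$.

Let $W_i\subset V_i$ be the set of solutions of (\ref{conditions}). Let $W\subset V$ be the set of classes whose restriction to each $Z_i$ is the restriction of an element of $W_i$. By (\ref{MV}), every pair in $W_1\times W_2$ occurs in this way, and $W+\delta=W$. By Theorem \ref{product} and Lemma \ref{elliptic},
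\begin{equation}\label{nonzero}
\{X,w\}=1\qquad\hbox{for all }w\in W\ .
\end{equation}

\medskip\noindent
\emph{Step 1. The span of $W$ has codimension at most $2$ in $V$.}

The equations $v\cdot S_i=v\cdot F_i=1$ define an affine subspace $\mathbb A_i\subset V_i$ of codimension 2. The set $W_i$ is a level set in $\mathbb A_i$ of the quadratic function $v\mapsto\frac12v^2\in\Z_2$, whose polarization is the intersection form.

Suppose that $W_i$ were contained in an affine hyperplane of $\mathbb A_i$. The quadratic function would be constant on the complementary hyperplane. The intersection form would then vanish on a subspace of codimension 3 in $V_i$. This is impossible, since the form is non-degenerate and $r_i\geq22$.

So $W_i$ spans $\mathbb A_i$ affinely. Since $0\notin\mathbb A_1\times\mathbb A_2$, the linear span of $W_1\times W_2$ has dimension $r_1+r_2-3$. Its image modulo $\langle S_1,S_2\rangle$ has dimension at least $r_1+r_2-5$. The span of $W$ maps onto this image, and the kernel contains $\delta$. Its dimension is therefore at least $r_1+r_2-4=\dim V-2$.

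\medskip\noindent
\emph{Step 2. The intersection form vanishes on $W^\perp$.}

For $v\in V$ one has $\delta\cdot v=\langle\xi\cup v|_Y,[Y]\rangle$, where $\xi$ generates $H^1(\RP^3;\Z_2)$. Thus $\delta\cdot v=1$ exactly when $v|_Y\neq0$. The surfaces $F_i,\Sigma_i\subset Z_i$ define classes in $V$. For $w\in W$ we get
$$\delta\cdot w=F_i\cdot w=1\ ,\qquad \delta\cdot\delta=\delta\cdot F_i=\delta\cdot\Sigma_i=F_i\cdot F_j=0\ .$$
So $F_1+\delta$ and $F_2+\delta$ lie in $W^\perp$, and the form vanishes on their span. Pairing with $\Sigma_1$ and $\Sigma_2$ shows that they are independent. By Step 1 they span $W^\perp$.

\medskip\noindent
\emph{Step 3. Every connected sum decomposition of $X$ is trivial.}

Let $X=X'\#X''$, and let $V=V'\oplus V''$ be the corresponding orthogonal splitting. By (\ref{nonzero}) and Theorem \ref{vanishing},
$$W\subset V'\cup V''\ .$$
Write $\delta=\delta'+\delta''$, and suppose that both components are non-zero. For $w\in W$, the two elements $w$ and $w+\delta$ of $W$ cannot then lie in the same summand. Since their sum is $\delta$, they are $\delta'$ and $\delta''$. Thus $W$ has at most two elements, which contradicts Step 1.

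We may therefore assume $\delta\in V'$. Since $\delta\cdot w=1$, no $w\in W$ lies in $V''$. Hence $W\subset V'$ and $V''\subset W^\perp$. The form on $V''$ is non-degenerate, so Step 2 gives $V''=0$. Thus $X''$ is simply connected with $b_2=0$, that is, a homotopy sphere.
\end{proof}

\begin{re}
We indicate why the $S^1$-equivariant invariants of \cite{BF} and \cite{OT} do not detect these manifolds (compare \cite{B2}). This remark is not used in the proofs.

Since $X$ is not spin, the gluing map exchanges the two $Spin^c$-structures of $\RP^3$. So for any $Spin^c$-structure on $X$, one of its restrictions to the $Z_i$ extends to $X_i$ with $c_1\cdot S_i=\pm2$. This Chern class is not a multiple of the fiber, so the corresponding cohomotopy invariant of $E(n_i)$ vanishes. The relative invariant of $N$ is an equivalence. The gluing theorem of \cite{M} then shows that the invariants of $Z_i$ and of $X$ vanish as well. In instanton theory this mismatch does not occur, because $\RP^3$ has only one flat connection with $w_2\neq0$.
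\end{re}

\section{Appendix}

\subsection{The relative index of a family over a disk}\label{relative}

Let $P=(P_z)_{z\in\Delta}$ be a continuous family of real Fredholm operators which are invertible on $\partial\Delta$. Choose $U$ and $K$ as in Section \ref{defind}, with $\dim U\geq3$. The maps $P_z:K_z\to U$ trivialize $K$ over $\partial\Delta$. The \emph{relative index}
$$\iota(P)\in\pi_1(SO(\dim U))=\Z_2$$
is the obstruction to extending this trivialization over $\Delta$. It is independent of $U$, and is invariant under homotopies which stay invertible on $\partial\Delta$.

\begin{re}\label{augment}
Let $(D_z)$ be a family of index $1$, and let $\ell$ be a functional such that $(D_z,\ell)$ is invertible on $\partial\Delta$. Choose $U$ and $K$ for the family $D$. Then $U\oplus\R$ can be used for the family $(D,\ell)$, and gives the same bundle $K$. The boundary trivialization $(D_z,\ell):K_z\to U\oplus\R$ is the one obtained from (\ref{exact}) and from $\ell:\ker D_z\cong\R$. So $\iota(D,\ell)$ is the relative class $w_2$ of the index bundle of $D$, for the trivialization of the kernels by $\ell$.
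\end{re}

\begin{lm}\label{equivariant}
Suppose that the source and the target of $P$ are each the sum of a real Hilbert space with trivial $S^1$-action and a complex Hilbert space with the standard action. Suppose that $P_{\zeta z}=\zeta P_z\zeta^{-1}$ for $\zeta\in S^1$. Then $P_0$ is the sum of a real operator $P'$ and a complex linear operator $P''$, and
$$\iota(P)\equiv\ind_\C P''\pmod2\ .$$
\end{lm}

\begin{proof}
The first assertion holds because $P_0$ commutes with $S^1$. Choose $U=U'\oplus U''$ invariant, with $U''$ its complex part. Then $K$ is an equivariant bundle over $\Delta$, with central fiber $K_0=K'\oplus K''$. Radial parallel transport for an invariant connection gives an equivariant trivialization $K\cong\Delta\times K_0$.

In this trivialization, the boundary isomorphisms $K_0\to U$ form the loop $\zeta\mapsto\zeta P_1\zeta^{-1}$. Scalar multiplication on $\C^j$ represents $j$ times the generator of the stable group $\pi_1(SO)$. Hence
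$$\iota(P)\equiv\dim_\C U''-\dim_\C K''\equiv\ind_\C P''\pmod2\ .$$
\end{proof}

\subsection{Gluing families of operators}

Let $Z_1$, $Z_2$ and $(X,g_T)$ be as in Section \ref{necks}. Let $P_z:L^2_1\to L^2$, $z\in\Delta$, be a continuous family of first order elliptic operators on $Z_1$, invertible on $\partial\Delta$. Let $Q=(Q',\ell):L^2_1\to L^2\oplus\R$ be invertible, where $Q'$ is a first order elliptic operator on $Z_2$ and $\ell$ is the $L^2$ product with a compactly supported section.

We assume that, under the identification of the ends, $P_z$ and $Q'$ converge exponentially and uniformly in $z$ to the same operator $\partial_t+\mathcal L$. Here $\mathcal L$ is an \emph{invertible} self-adjoint elliptic operator on $Y$. In the proof of Theorem \ref{product}, invertibility is provided by the weight, which shifts the spectrum by $\varepsilon$. Cutting off the coefficients gives operators $P_z\#Q$ on $X$.

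\begin{lm}\label{lingluing}
For large $T$ the operators $P_z\#Q$ are invertible on $\partial\Delta$, with inverses bounded independently of $T$, and $\iota(P\#Q)=\iota(P)$.
\end{lm}

\begin{proof}
This is the linear gluing construction of \cite[Section 3.3]{D2}, with a parameter. Choose $U$ for the family $P$ to consist of smooth compactly supported sections. The operators
$$\tilde P_z(a,u)=P_za-u\ ,\qquad u\in U\ ,$$
are surjective. Their kernels form the bundle $K$, and the map $K_z\to U$ becomes the projection $(a,u)\mapsto u$.

Choose right inverses of $\tilde P_z$ depending continuously on $z$. Patch them with $Q^{-1}$, using cut-off functions on the neck whose derivatives are $O(1/T)$. This gives right inverses of $\tilde P_z\#Q$ up to an error whose norm tends to zero uniformly in $z$. For large $T$ a Neumann series corrects them to exact right inverses, which are continuous in $z$ and bounded independently of $T$.

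Let $K^T_z$ be the kernel of $\tilde P_z\#Q$. Cut off an element of $K_z$ on the neck and correct it with the right inverse. This defines a bundle map $K\to K^T$. On unit vectors it changes the norm and the $U$-component by quantities which tend to zero uniformly. So it is injective for large $T$, and it is an isomorphism by additivity of the index.

Under this isomorphism the projections $K^T_z\to U$ converge uniformly to the projections $K_z\to U$. For large $T$ they are therefore isomorphisms on $\partial\Delta$, and they define a homotopic trivialization there. This proves the invertibility and the equality of the relative indices. The same construction over $\partial\Delta$, with $U=0$, gives the uniform bound on the inverses.
\end{proof}

\end{document}
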